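\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\inv}{^{-1}}
\newcommand{\Mt}{\widetilde M}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Positive cones in hyperbolic groups]{Finitely generated positive cones in hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct non-elementary hyperbolic groups with a positive cone which is finitely generated as a semigroup, and hence with an isolated left-order. Every sufficiently large integer is the rank of such a cone in infinitely many hyperbolic groups. The construction starts from a regular positive cone for the fundamental group of a closed hyperbolic $3$-manifold carrying an $\R$-covered Anosov flow, which already answers a question of Antol\'in, Rivas and Su. We also strengthen Su's theorem on quasi-geodesic languages. A regular positive cone language is superlinearly distorted in an acylindrically hyperbolic group, and at least exponentially distorted in a non-elementary hyperbolic group. The exponential bound is attained.
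\end{abstract}

\maketitle

\section{Introduction}

A left-invariant total order on a group is determined by its \emph{positive cone}, the semigroup of elements larger than the identity. A positive cone is \emph{regular} if it is the set of elements spelled by the words that some finite state automaton accepts. The simplest regular cones are those which are finitely generated as semigroups. For these, the least number of generators is called the \emph{rank}.

Negative curvature has so far appeared as an obstruction to regularity. Hermiller and \v{S}uni\'c \cite{HS} showed that free products have no regular positive cones, and Alonso, Antol\'in, Brum and Rivas \cite{AABR} showed the same for non-abelian limit groups, which include hyperbolic orientable surface groups. Extending an argument of Calegari \cite{Cal}, Su \cite[Theorem 1.4]{Su} proved that no positive cone of a finitely generated acylindrically hyperbolic group is represented by a regular language of quasi-geodesics. Antol\'in, Rivas and Su \cite[Section 1]{ARS} then asked whether any non-elementary hyperbolic group has a regular positive cone. We show that the answer is yes, and that the cone can even be finitely generated.

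\begin{theorem}\label{thm-fg}
There exist non-elementary hyperbolic groups with a finitely generated positive cone. Moreover, for every sufficiently large integer $k$, there are infinitely many pairwise non-isomorphic non-elementary hyperbolic groups which admit a positive cone of rank $k$.
\end{theorem}

\begin{corollary}\label{cor-iso}
There exist non-elementary hyperbolic groups with an isolated left-order.
\end{corollary}

Finitely generated positive cones were known for braid groups \cite{DD}, for torus knot groups and various amalgams built from them \cite{Nav,Ito1,Deh}, and for $F_n\times\Z$ with $n$ even \cite{Su,Su26}. Su \cite[Theorem 1.2]{Su} realized every rank $k\ge3$, using groups with infinite centre. To our knowledge, every earlier example other than $\Z$ contains $\Z^2$.

Our basic examples are HNN extensions $\gen{\pi_1(M),t: t\alpha t\inv=\beta}$, where $M$ is a closed hyperbolic $3$-manifold as in the next theorem.

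\begin{theorem}\label{thm-flow}
Let $M$ be a closed $3$-manifold carrying an $\R$-covered Anosov flow whose unstable bundle is orientable. Then $\pi_1(M)$ has a regular positive cone. In particular, there are closed hyperbolic $3$-manifolds whose fundamental groups have regular positive cones.
\end{theorem}

The order is the familiar one given by the action on the stable leaf space, based at a periodic leaf. The language that we find for it uses both a generator $\gamma$ of the stabilizer of that leaf and its inverse, so it does not give finite generation. We get around this by ordering two copies of $\pi_1(M)$, with $\gamma$ running backwards in one and forwards in the other. The stable letter $t$ then identifies the two copies. This last step adapts Ito's construction of isolated orders on amalgamated products \cite{Ito2}. Ito left open whether his cones are finitely generated. We show that they are when the factors have finitely generated cones and the amalgamated subgroup is cyclic (Corollary \ref{cor-amalgam}).

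Theorem \ref{thm-flow} shows that the quasi-geodesic hypothesis cannot be deleted from Su's theorem. For hyperbolic groups we determine how far it can be weakened. Given a language $L$ representing a positive cone, let $\Delta_L(n)$ be the least $\ell$ such that every positive element of word length at most $n$ has a representative in $L$ with at most $\ell$ letters. If $L$ is quasi-geodesic then $\Delta_L$ grows linearly, so part (1) below contains \cite[Theorem 1.4]{Su}.

\begin{theorem}\label{thm-dist}
Let $L$ be a regular language representing a positive cone of a finitely generated group $G$.
\begin{enumerate}
\item If $G$ is acylindrically hyperbolic, then $\Delta_L(n)/n\to\infty$.
\item If $G$ is non-elementary hyperbolic, then there is $c>0$ such that $\Delta_L(n)\ge 2^{cn}$ for all large $n$.
\end{enumerate}
The second bound is sharp. If $M$ is hyperbolic in Theorem \ref{thm-flow}, then the language can be chosen with $\Delta_L(n)\le 2^{Cn}$ for some $C$ and all $n\geq1$.
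\end{theorem}

We do not know the least possible rank in Theorem \ref{thm-fg}, nor whether the fundamental group of a closed hyperbolic $3$-manifold can itself have a finitely generated positive cone.

Section \ref{sec-bg} fixes terminology and states the results on Anosov flows that we use. In Section \ref{sec-flow} we prove Theorem \ref{thm-flow} and the upper bound in Theorem \ref{thm-dist}. Section \ref{sec-tree}, which does not involve flows, explains how to glue ordered sets along a tree. We combine the two in Section \ref{sec-hyp} to prove Theorem \ref{thm-fg}. Section \ref{sec-dist} contains the lower bounds of Theorem \ref{thm-dist} and is independent of Sections \ref{sec-flow}--\ref{sec-hyp}.

\section{Background}\label{sec-bg}

We refer to \cite{DNR} for orders, to \cite{BH} for hyperbolic spaces, and to \cite{FH} for the basic theory of Anosov flows.

\subsection{Left-orders and positive cones}\label{ss-ord}
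A \emph{positive cone} of $G$ is a subsemigroup $P$ with $G=P\sqcup\{1\}\sqcup P\inv$. It defines a left-order by $g<h\iff g\inv h\in P$. Suppose that $P$ is the semigroup $\gen Y^+$ generated by a finite set $Y$. Then no other left-order makes all of $Y$ positive, so the order is isolated in the space of left-orders. Thus Corollary \ref{cor-iso} follows from Theorem \ref{thm-fg}. Since $y_1\cdots y_k>y_1$ for $y_i\in Y$ and $k\ge2$, the least element $b$ of $Y$ is the least element of $P$, and it lies in every generating set of $P$. Each $g\in G$ then has successor $gb$ and predecessor $gb\inv$.

A \emph{positive cone of $H$ relative to} a subgroup $C$ is a subsemigroup $Q$ with $H=Q\sqcup C\sqcup Q\inv$. In this case $CQC=Q$, and $gC<hC\iff g\inv h\in Q$ defines an invariant total order on $H/C$. The union of $Q$ with a positive cone of $C$ is a positive cone of $H$.

We call a subset of a totally ordered set \emph{cofinal} if it is unbounded both above and below.

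\begin{definition}[Generating an order]\label{def-gen}
Let $\Omega$ be a totally ordered set. A set $E$ of increasing pairs \emph{generates} the order if, whenever $z<z'$, there is a finite chain $z=z_0,\dots,z_k=z'$ with every $(z_{i-1},z_i)$ in $E$.
\end{definition}

If a left-order on $G$ is generated by the $G$-translates of pairs $(g_i,g_i')$, then its positive cone is generated as a semigroup by the elements $g_i\inv g_i'$.

\subsection{Regular languages}
A language over a finite alphabet is \emph{regular} if a finite state automaton accepts it. Finite languages are regular, and regularity is preserved by union, concatenation and the operations $L\mapsto L^*$ and $L\mapsto L^+=LL^*$. Our alphabets are finite generating sets of a group, $|g|$ denotes word length, and a language \emph{represents} the set of elements to which its words evaluate. The assertions of Theorem \ref{thm-dist} do not depend on which word metric is used.

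\subsection{Anosov flows}\label{ss-flow}
A smooth flow $\phi_t$ on a closed Riemannian $3$-manifold $M$, generated by a nowhere zero vector field $V$, is \emph{Anosov} if there is a continuous invariant splitting $TM=\R V\oplus E^s\oplus E^u$ into line bundles such that $D\phi_t$ contracts $E^s$ and expands $E^u$ uniformly exponentially. The bundle $\R V\oplus E^s$ is tangent to the \emph{weak stable foliation}, and $E^u$ is tangent to the \emph{strong unstable foliation}. We lift everything to the universal cover $\Mt$. The word \emph{leaf} will always mean a weak stable leaf in $\Mt$, and an \emph{unstable arc} is an arc in a strong unstable leaf. We write $d$ for distance in $\Mt$ and $d_s$ for path distance within a leaf.

The flow is \emph{$\R$-covered} if the space of leaves is homeomorphic to $\R$. Suppose that this holds and that $E^u$ is oriented. Let $h:\Mt\to\R$ be the quotient map, which we call \emph{height}. Let $u_r(y)$ be the point at signed arclength $r$ from $y$ on its strong unstable leaf. The map $r\mapsto h(u_r(y))$ is locally injective, so we may orient $\R$ to make it strictly increasing for all $y$. The group $\pi_1(M)$ acts on $\R$ by increasing homeomorphisms, and $h$ is equivariant.

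\begin{theorem}[Barbot \cite{Bar}, Fenley \cite{Fen}]\label{thm-BF}
Let $\phi_t$ be an $\R$-covered Anosov flow on $M$ with $E^u$ orientable.
\begin{enumerate}
\item The flow is transitive. Hence it has closed orbits, and every leaf has dense image in $M$.
\item If $M$ is hyperbolic, then the leaf space can be identified with $\R$ so that the action of $\pi_1(M)$ commutes with $x\mapsto x+1$.
\end{enumerate}
Moreover, there are closed hyperbolic $3$-manifolds carrying such flows.
\end{theorem}

Transitivity is \cite[Th\'eor\`eme 2.5]{Bar}. In (2) the flow is not a suspension, so it is skew, and $x\mapsto x+1$ is the one-step-up map; see also \cite{BM}. The examples come from \cite[Theorem 2.7]{Fen} and include the hyperbolic integral surgeries on the figure-eight knot. Orientability of $E^u$ can always be arranged in a double cover.

\section{$\R$-covered Anosov flows give regular positive cones}\label{sec-flow}

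Throughout this section $\phi_t$ is an $\R$-covered Anosov flow with $E^u$ oriented, and $H=\pi_1(M)$. After rescaling time, we may assume that $\phi_1$ multiplies the length of every unstable arc by a factor between $2$ and some constant $\Lambda$. Let $c_0=\max|V|$.

Fix a point $o\in\Mt$ lying over a closed orbit of least period $T_0$, and let $\gamma\in H$ satisfy $\gamma o=\phi_{T_0}(o)$. Let $W$ be the leaf through $o$, and let $\xi=h(o)$. It is standard that the stabilizer of $W$ is the infinite cyclic group $\gen\gamma$. Therefore
\[
Q=\{g\in H: g\xi>\xi\}
\]
is a positive cone relative to $\gen\gamma$. We measure the distortion of leaves by
\[
\omega(r)=\sup\{d_s(y,y') : h(y)=h(y'),\ d(y,y')\le r\}.
\]

\begin{proposition}\label{prop-Q}
There is a finite set $S\subset Q$ such that $Q$ is represented by the regular language
\[
L_Q=\bigl(\gamma^*\,S\,(\gamma\inv)^*\bigr)^+ .
\]
Moreover, there is a constant $C$ such that each $g\in Q$ has a representative in $L_Q$ of length at most $C(n+1)(\omega(n+C)+1)$, where $n=d(o,go)$.
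\end{proposition}

The proof needs four lemmas. Of the first, only part (1) is needed for regularity.

\begin{lemma}\label{lem-omega}
\begin{enumerate}
\item The number $\omega(r)$ is finite for every $r$.
\item If $M$ is hyperbolic, then $\omega$ grows at most exponentially.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise there are $y_n,y_n'$ of equal height with $d(y_n,y_n')\le r$ and $d_s(y_n,y'_n)\to\infty$. After translating by $H$ and passing to a subsequence, they converge to points $y,y'$. These have equal height, so they are joined by a path in a leaf. Cover this path by foliation charts. For large $n$ we obtain a path of bounded length in the leaf of $y_n$, from $y_n$ to a point on the strong unstable leaf of $y_n'$. Since $h$ is injective on strong unstable leaves, that point is $y_n'$. This is a contradiction.

(2) Use the coordinate of Theorem \ref{thm-BF}(2). There is an integer $K\geq1$ with the following properties.
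\begin{itemize}
\item If $d(y,z)\le1$, then $|h(y)-h(z)|\le K$.
\item If $|x-h(y)|\le1$, then some point of height $x$ lies within distance $K$ of $y$.
\end{itemize}
Indeed, such a $K$ exists for $y$ in a compact fundamental set, and both properties are $H$-invariant because $H$ commutes with integer translations.

Fix $x\in\R$, and put $j(y)=\lfloor h(y)-x\rfloor$. For each $y\in\Mt$ choose points $y^{(j)}$ of height $x+j$, for all $j\in\Z$, such that $d(y,y^{(j(y))})\le K$ and $d(y^{(j)},y^{(j+1)})\le K$. If $h(y)=x$, take $y^{(0)}=y$.

Let $d(y,z)\le 1$ and put $\ell_j=d_s(y^{(j)},z^{(j)})$. Since $|j(y)-j(z)|\le K$, we have $\ell_{j(y)}\le\omega(K^2+2K+1)$. Cut a path from $y^{(j)}$ to $z^{(j)}$ in their leaf into at most $\ell_j+2$ pieces of length at most $1$. Moving each division point by at most $K$ to the leaf of height $x+j\pm1$ gives
\[
\ell_{j\pm1}\le\omega(2K+1)\,(\ell_j+2).
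\]
Hence $\ell_0\le B^{|j(y)|+1}$ for a constant $B\geq 1$ independent of $x$.

Two points of height $x$ at distance at most $n\in\mathbb N$ are joined by $n$ steps of length at most $1$, and every point $y$ visited has $|j(y)|\le Kn$. Thus $\omega(n)\le nB^{Kn+1}$.
\end{proof}

\begin{lemma}\label{lem-mark}
There is $R>0$ such that, for every open unstable arc $J$ of length $1$, there are $g\in H$ and $y\in J\cap gW$ with $d_s(y,go)<R$.
\end{lemma}

In this situation we say that $g$ \emph{marks} $J$. Note that then $g\xi\in h(J)$.

\begin{proof}
The leaves meeting $J$ form an open set, so by Theorem \ref{thm-BF}(1) one of them is a translate $gW$. Thus some $R$ works for $J$. By transversality, the same $g$ and $R$ work for all arcs close to $J$. The space of such arcs is compact modulo $H$, so one $R$ works for all of them.
\end{proof}

\begin{lemma}\label{lem-conv}
There is $C_1\geq1$ with the following property. If $y\in gW$, $d_s(y,go)\le N$ and $T\ge C_1(N+1)$, then $d(\phi_T(y),g\gamma^io)\le C_1$ for some integer $i$ with $0\le i\le C_1T$.
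\end{lemma}

\begin{proof}
We may assume that $g=1$. Let $\sigma:[0,\ell]\to W$ be a unit speed path from $o$ to $y$ with $\ell\le N+1$. Write $\sigma'(r)=a(r)V+v(r)$ with $v(r)\in E^s$. Then $|a|,|v|\le c$ for a constant $c$ depending only on the flow. Put $A(r)=\int_r^\ell a$, so that $|A|\le c(N+1)$.

The path $r\mapsto\phi_{T+A(r)}(\sigma(r))$ joins $\phi_{T+A(0)}(o)$ to $\phi_T(y)$, and its derivative is $D\phi_{T+A(r)}v(r)$. Its length is therefore at most $c'(N+1)\lambda^{T-c(N+1)}$, for constants $c'$ and $\lambda<1$. If $C_1$ is large, this is at most $1$, and $0\le T+A(0)\le2T$. Finally, $\phi_{T+A(0)}(o)$ is within $c_0T_0$ of $\gamma^io$ for $i=\lfloor(T+A(0))/T_0\rfloor$.
\end{proof}

We can now define the finite set
\[
S=\{s\in Q: d(o,so)\le D\},\qquad D=2R+2C_1+4\Lambda+c_0+4 .
\]
Observe that $f\inv f'\in S$ whenever $f\xi<f'\xi$ and $d(fo,f'o)\le D$.

The next lemma joins two nearby translates of $W$. The path follows a lift of the closed orbit forwards, and returns against the flow while gaining height. It then crosses over, runs forwards again while still gaining height, and follows the second lift backwards.

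\begin{lemma}\label{lem-stairs}
There is a constant $C_2$ with the following property. Suppose that $y\in gW$ and $y'=u_r(y)\in g'W$, where $0<r\le4$, and that $d_s(y,go)\le N$ and $d_s(y',g'o)\le N$. Then
\[
g\inv g'=\gamma^i s_1\cdots s_k\gamma^{-j}
\]
with $s_1,\dots,s_k\in S$, $k\ge1$, $i,j\ge0$ and $i+j+k\le C_2(N+1)$.
\end{lemma}

\begin{proof}
Let $T=\lceil C_1(N+1)\rceil$, $y_n=\phi_n(y)$ and $y'_n=\phi_n(y')$. By Lemma \ref{lem-conv}, there are $i,j\in[0,C_1T]$ such that $g\gamma^io$ and $g'\gamma^jo$ are within $C_1$ of $y_T$ and $y'_T$ respectively. Let $r_n$ be the length of the unstable arc from $y_n$ to $y'_n$. If $r_T\le4$, then $(g\gamma^i)\inv g'\gamma^j\in S$ and we are done.

Otherwise, let $m\in[1,T]$ be the first integer with $r_m>4$. Then $r_m\le4\Lambda$. For $m\le n\le T$, consider the arcs
\[
J_n=\{u_\theta(y_n):1<\theta<2\},\qquad J_n'=\{u_\theta(y'_n):-2<\theta<-1\}.
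\]
The map $\phi_1$ preserves heights and at least doubles unstable lengths, so $\phi_1(J_n)$ lies beyond $u_2(y_{n+1})$. This gives $h(J_{n+1})<h(J_n)$, and similarly $h(J'_n)<h(J'_{n+1})$. Since $r_m>4$, we obtain
\[
g\xi<h(J_T)<\dots<h(J_m)<h(J'_m)<\dots<h(J'_T)<g'\xi .
\]
Let $f_n$ mark $J_n$ and let $f'_n$ mark $J_n'$. Then $f_no$ and $f_n'o$ are within $R+2$ of $y_n$ and $y_n'$ respectively. Along the sequence
\[
g\gamma^i,\ f_T,\dots,f_m,\ f'_m,\dots,f'_T,\ g'\gamma^j,
\]
the image of $\xi$ strictly increases and the image of $o$ moves by at most $D$ at each step. Hence $(g\gamma^i)\inv g'\gamma^j$ is a product of at most $2T+1$ elements of $S$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-Q}]
Every word of $L_Q$ represents an element of $Q$. Conversely, let $g\in Q$ and $n=d(o,go)$. By cocompactness, there is $\eps>0$ such that for every $y$ the heights in the closed $\eps$-ball around $y$ lie in the open interval
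\[
I(y)=\bigl(h(u_{-1}(y)),\,h(u_1(y))\bigr).
\]
Choose an $\eps$-dense set $F$ of at most $n/\eps+2$ points on a geodesic from $o$ to $go$. The intervals $I(z)$, for $z\in F$, cover $[\xi,g\xi]$.

We define $g_0=1,g_1,\dots$ inductively. Given $g_j$ with $\xi\le g_j\xi<g\xi$, choose $z\in F$ with $g_j\xi\in I(z)$. If $g\xi\le h(u_2(z))$, set $g_{j+1}=g$ and stop. Otherwise let $g_{j+1}$ mark $\{u_\theta(z):1<\theta<2\}$. Then $g_{j+1}\xi$ lies below $g\xi$ and above $I(z)$, so $z$ is never chosen again. The process therefore stops after at most $|F|$ steps.

At each step, the leaves $g_jW$ and $g_{j+1}W$ cross the arc $\{u_\theta(z):-1\le \theta\le2\}$ at points $y$ and $y'=u_r(y)$ with $0<r\le3$. All the points $g_jo$ are within $R+2$ of the geodesic, hence within $n+R+4$ of $y$ and $y'$. Lemma \ref{lem-stairs} now applies with $N=\omega(n+R+4)$, and expresses $g_j\inv g_{j+1}$ as a word of $L_Q$ of length at most $C_2(N+1)$. Concatenating these words proves the proposition.
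\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-flow} and of the upper bound in Theorem \ref{thm-dist}]
The regular language $L=L_Q\cup\gamma^+$ represents the positive cone $Q\cup\gen\gamma^+$. Hyperbolic examples exist by Theorem \ref{thm-BF}. If $M$ is hyperbolic, then $\gen\gamma$ is undistorted in $H$. Since $d(o,go)$ is at most a constant times $|g|$, Proposition \ref{prop-Q} and Lemma \ref{lem-omega}(2) show that $\Delta_L$ grows at most exponentially.
\end{proof}

\section{Gluing orders along a tree}\label{sec-tree}

In this section we turn a relative cone like that of Proposition \ref{prop-Q} into a finitely generated positive cone of an HNN extension. The way in which the vertex orders are interleaved is due to Ito \cite{Ito2} in the case of amalgams. What we add is a version allowing several orbits at a vertex, and a generating set for the resulting order.

\subsection{Trees of orders}

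\begin{definition}[Tree of orders]\label{def-tree}
Let $\T$ be a tree with oriented edges. Let $\Omega$ be a set partitioned into subsets $C_e$ indexed by the edges of $\T$, and write $e(z)$ for the edge with $z\in C_{e(z)}$. For a vertex $v$, let $\Omega_v$ be the union of the $C_e$ with $e$ incident to $v$. An element $z\in\Omega_v$ is \emph{outgoing} at $v$ if $e(z)$ starts at $v$, and \emph{incoming} otherwise. A \emph{tree of orders} consists of these data and a total order on each $\Omega_v$, such that:
\begin{enumerate}
\item[(T1)] in $\Omega_v$, every outgoing element has a successor, which is outgoing, and every incoming element has a predecessor, which is incoming;
\item[(T2)] for each edge $e$, from $v$ to $w$ say, we can write $C_e=\{c_n:n\in\Z\}$ so that the sequence $(c_n)$ is increasing and cofinal in both $\Omega_v$ and $\Omega_w$.
\end{enumerate}
In the notation of (T2), a \emph{bridge} is a pair $(y,y')$, where $y$ is the predecessor of $c_{n+1}$ in $\Omega_w$ and $y'$ is the successor of $c_n$ in $\Omega_v$, for some $n$.
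\end{definition}

\begin{proposition}\label{prop-tree}
For every tree of orders, there is a total order on $\Omega$ which extends the orders on the $\Omega_v$ and is generated by the bridges together with the increasing pairs of the $\Omega_v$. Each $\Omega_v$ is cofinal in $\Omega$. The order is invariant under every automorphism of the tree of orders.
\end{proposition}

\begin{proof}
\emph{Step 1: projections.} Enlarge $\Omega_v$ to an ordered set $\widehat\Omega_v$ by inserting a new point $z^\sharp$ immediately after each outgoing $z$, and immediately before each incoming $z$. By (T1), no two new points compete for the same place.

Let $e$ be an edge from $v$ to $w$, with $C_e=\{c_n\}$. We give each point of $\widehat\Omega_v$ and of $\widehat\Omega_w$ an \emph{$e$-index}, as follows.
\[
\begin{array}{c|ccc}
e\text{-index} & 3n & 3n+1 & 3n+2\\ \hline
y\in\widehat\Omega_v & y=c_n & y=c_n^\sharp & c_n^\sharp<y<c_{n+1}\\[2pt]
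y\in\widehat\Omega_w & y=c_n & c_n<y<c_{n+1}^\sharp & y=c_{n+1}^\sharp
\end{array}
\]
By (T2), the $e$-index is defined everywhere. It is non-decreasing on both sets.

For $z\in\Omega$ we define a point $\rho_v(z)\in\widehat\Omega_v$ for every vertex $v$, working outwards from $e(z)$. At both ends of $e(z)$ we put $\rho_v(z)=z$. Let $e\ne e(z)$, and suppose that the projection of $z$ has been defined at the end of $e$ nearer to $e(z)$, where it has the form $c$ or $c^\sharp$ with $c\notin C_e$. Its $e$-index is congruent modulo $3$ to $2$ if this end is the initial vertex of $e$, and to $1$ otherwise. At the other end of $e$, exactly one point has the same $e$-index, and it is of the form $c_n^\sharp$. We take this point to be the projection of $z$ there.

Thus, for every edge $e$ from $v$ to $w$, the points $\rho_v(z)$ and $\rho_w(z)$ have a common $e$-index $i_e(z)$. Modulo $3$, it is $0$ if $z\in C_e$, it is $1$ if $e(z)$ is on the side of $w$, and it is $2$ if $e(z)$ is on the side of $v$.

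\emph{Step 2: the order.} The \emph{span} of $z$ and $z'$ is the smallest subtree containing $e(z)$ and $e(z')$. Let $z\ne z'$. For each edge $e$ of the span we have $i_e(z)\ne i_e(z')$, because either the residues differ or $z,z'$ are distinct elements of $C_e$. By monotonicity of the $e$-index, the projections of $z$ and $z'$ at each end of $e$ are distinct and compare in the same way as $i_e(z)$ and $i_e(z')$. As the span is connected, the comparison is the same at all of its edges and vertices. We declare that $z<z'$ if $\rho_v(z)<\rho_v(z')$ for some, equivalently every, vertex $v$ of the span.

The three spans determined by three elements have a vertex in common, so this relation is transitive. It is therefore a total order, and it is invariant by construction. If $y\in\Omega_v$, then $v$ lies in the span of $y$ and any $z$, so $z$ compares with $y$ as $\rho_v(z)$ does. Hence the order extends that of $\Omega_v$, and $\Omega_v$ is cofinal. A bridge $(y,y')$ over $e$ is increasing, since $e$ lies in its span and $i_e(y)\le3n+1<3n+2\le i_e(y')$.

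\emph{Step 3: generation.} Let $z<z'$. We find a chain from $z$ to $z'$ by induction on the number of edges in their span. If there are at most two, then $z$ and $z'$ lie in a common $\Omega_v$. Otherwise the span has an edge $e$, from $v$ to $w$ say, with $e(z)$ and $e(z')$ on opposite sides. The numbers $i_e(z)<i_e(z')$ are not multiples of $3$.

Suppose that $i_e(z)<3n<i_e(z')$ for some $n$. Then $z<c_n<z'$. The pairs $(z,c_n)$ and $(c_n,z')$ have shorter spans, and induction applies.

Otherwise $i_e(z)=3n+1$ and $i_e(z')=3n+2$ for some $n$. So $e(z)$ is on the side of $w$ and $e(z')$ is on the side of $v$. Let $(y,y')$ be the bridge over $e$ corresponding to $n$. By (T1), $y$ is incoming at $w$, so it is the predecessor of $c_{n+1}^\sharp$ in $\widehat\Omega_w$. Since $\rho_w(z)<c_{n+1}^\sharp$, we get $\rho_w(z)\le y$, and hence $z\le y$. In the same way $y'\le z'$.

Let $a$ be the number of edges in the span of $z$ and $z'$ which lie on the side of $w$, so that this span has at least $a+2$ edges. Since $e(y)$ is incident to $w$, the span of $z$ and $y$ has at most $a+1$ edges. Likewise, the span of $y'$ and $z'$ is shorter than that of $z$ and $z'$. By induction there are chains, possibly trivial, from $z$ to $y$ and from $y'$ to $z'$. The bridge joins them.
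\end{proof}

\subsection{Amalgams and HNN extensions}

The order in the first corollary is the one which Ito proved to be isolated in \cite{Ito2}.

\begin{corollary}\label{cor-amalgam}
For $i=1,2$, let $G_i$ have a positive cone $P_i$ generated by a finite set $Y_i$, with least element $b_i$. Let $\alpha_i\in P_i$ generate a cofinal subgroup. Let $G$ be the amalgamated product in which $\alpha_1$ and $\alpha_2$ are identified to an element $\alpha$. Then
\[
Y_1\cup Y_2\cup\{b_2\alpha\inv b_1\}
\]
generates a positive cone of $G$, and $G_1$ is cofinal in $G$.
\end{corollary}

\begin{proof}
Let $\T$ be the Bass--Serre tree, with the edge $g\gen\alpha$ running from $gG_1$ to $gG_2$. Let $\Omega=G$, with $C_e$ the coset $e$ itself. Then $\Omega_{gG_i}=gG_i$, which we order by translating the order of $G_i$. All of its elements are outgoing if $i=1$ and incoming if $i=2$, so this is a tree of orders. The bridges are the translates of $(\alpha b_2\inv,b_1)$. Apply Proposition \ref{prop-tree}.
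\end{proof}

\begin{proposition}\label{prop-HNN}
Let $Q$ be a positive cone of a group $H$ relative to an infinite cyclic subgroup $\gen\gamma$. Suppose that there is a finite set $S$ such that $Q$ is generated as a semigroup by
\[
\{\gamma^is\gamma^{-j}: s\in S,\ i,j\ge0\}.
\]
Let $\alpha,\beta\in Q$ be such that $\gen\alpha$ and $\gen\beta$ have cofinal images in $H/\gen\gamma$. Then the finite set
\[
\{\gamma\inv,\ \ t,\ \ t\inv\gamma t,\ \ t\inv\gamma t\alpha\inv\gamma\inv\}\ \cup\ t\inv S
\]
generates a positive cone of $G=\gen{H,t: t\alpha t\inv=\beta}$. This cone contains $Q$, and $H$ is cofinal in $G$.
\end{proposition}

\begin{proof}
We first order the subset $H\sqcup Ht$ of $G$. It is partitioned into blocks $g\gen\gamma\sqcup g\gen\gamma t$, which we order as the cosets $g\gen\gamma$ are ordered by $Q$. Within a block we put
\begin{equation}\label{eq-block}
\dots<g\gamma<g<g\gamma\inv<\cdots\quad<\quad\cdots<g\gamma\inv t<gt<g\gamma t<\cdots .
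\end{equation}
This is an $H$-invariant total order. We claim that it is generated by the $H$-translates of the pairs
\begin{equation}\label{eq-pairs}
(1,\gamma\inv),\qquad(1,t),\qquad(t,\gamma t),\qquad(t,s)\ \text{ for }s\in S .
\end{equation}
Write $z\to z'$ if there is a chain of such translates from $z$ to $z'$. The first and third pairs generate the order on each half of a block. For $n\in\Z$ and $m<\min(0,n)$, we have $g\to g\gamma^m\to g\gamma^mt\to g\gamma^nt$. This deals with pairs inside one block. Next, for $i,j\ge0$ and $s\in S$, and omitting trivial steps,
\[
g\to gt\to g\gamma^it\to g\gamma^is\to g\gamma^is\gamma^{-j}.
\]
By the hypothesis on $Q$, it follows that $g\to gt\to gq\to gqt$ for every $q\in Q$. This proves the claim.

Now let $\T$ be the Bass--Serre tree of $G$, with the edge $g\gen\alpha$ running from $gH$ to $gt\inv H$. Let $\Omega=G$, with $C_e$ the coset $e$ itself. Then $\Omega_H=H\sqcup Ht$, where the elements of $H$ are outgoing and those of $Ht$ are incoming. Give $\Omega_{gH}=g\Omega_H$ the translate of the order above.

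Condition (T1) is visible in \eqref{eq-block}. It suffices to check (T2) for the edge $\gen\alpha$, with $c_n=\alpha^n$. This sequence is increasing and cofinal in $\Omega_H$ by the hypothesis on $\alpha$. Since $\alpha^n=t\inv(\beta^nt)$, it is increasing and cofinal in $\Omega_{t\inv H}$ by the hypothesis on $\beta$.

The successor of $1$ in $\Omega_H$ is $\gamma\inv$. The predecessor of $\alpha$ in $\Omega_{t\inv H}$ is $t\inv\beta\gamma\inv t=\alpha t\inv\gamma\inv t$. So the bridges are the translates of $(\alpha t\inv\gamma\inv t,\ \gamma\inv)$. By Proposition \ref{prop-tree}, $G$ has a left-order generated by the translates of this pair and of the pairs \eqref{eq-pairs}. These give the stated generators. Finally, $H$ is cofinal in $\Omega_H$, which is cofinal in $G$.
\end{proof}

\begin{remark}
Take $H=\Z^2$ with basis $\gamma,s$, and take $S=\{s\}$ and $\alpha=\beta=s$. Then $G=F_2\times\Z$, and we recover Su's result \cite[Corollary 1.3]{Su} that this group has a finitely generated positive cone.
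\end{remark}

\section{Constructing hyperbolic groups with $k$-generated positive cones}\label{sec-hyp}

We now prove Theorem \ref{thm-fg}. Fix a closed hyperbolic $3$-manifold $M$ with a flow as in Theorem \ref{thm-BF}, and let $H$, $\gamma$, $\xi$, $Q$ and $S$ be as in Section \ref{sec-flow}. By Proposition \ref{prop-Q}, the cone $Q$ satisfies the hypothesis of Proposition \ref{prop-HNN}. It remains to choose the edge groups so that hyperbolicity is preserved.

Call a non-trivial element \emph{primitive} if it is not a proper power. Call two elements \emph{commensurable} if they have conjugate non-trivial powers. In a torsion-free hyperbolic group, every non-trivial element is a positive power of a primitive element, and a primitive element generates a malnormal subgroup. We use the following cases of the combination theorem.

\begin{theorem}[{Bestvina--Feighn \cite{BF}, Kharlampovich--Myasnikov \cite[Corollaries 1 and 2]{KM}}]\label{thm-comb}
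Let $G$ be a torsion-free hyperbolic group, and let $\alpha,\beta\in G$ be primitive.
\begin{enumerate}
\item If $\alpha$ and $\beta$ are not commensurable, then $\gen{G,t:t\alpha t\inv=\beta}$ is hyperbolic.
\item For $p\ge2$, the group $\gen{G,a:a^p=\alpha}$ is hyperbolic.
\end{enumerate}
\end{theorem}

Both groups are torsion-free, since finite subgroups fix a vertex of the Bass--Serre tree.

\begin{lemma}\label{lem-cofinal}
The group $H$ contains infinitely many pairwise non-commensurable primitive elements which move every point of the leaf space $\R$ to the right.
\end{lemma}

\begin{proof}
Use the coordinate of Theorem \ref{thm-BF}(2). The orbit $H\xi$ is dense, so some $f\in H$ has $f\xi\ge\xi+2$. Then $f(x)\ge x+1$ for all $x$. For any $g\in H$ the function $g(x)-x$ is bounded, so $f^Ng$ moves every point to the right when $N$ is large.

Suppose that finitely many elements have been chosen. The homogeneous quasimorphisms of a non-elementary hyperbolic group form an infinite-dimensional space \cite{EF}. So there is a non-zero one, $\psi$, which vanishes on $f$ and on the chosen elements. Take $g$ with $\psi(g)$ larger than the defect of $\psi$. Then $\psi(f^Ng)>0$ for all $N$. Take $N$ large, and write $f^Ng=\alpha^m$ with $\alpha$ primitive and $m\ge1$. Then $\alpha$ moves every point to the right, and $\psi(\alpha)\ne0$. Since $\psi$ is homogeneous and conjugation invariant, $\alpha$ is not commensurable with any of the chosen elements.
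\end{proof}

Let $\alpha,\beta,\alpha_1,\alpha_2,\dots$ be elements given by Lemma \ref{lem-cofinal}. Each lies in $Q$, and its powers send $\xi$ to a cofinal subset of $\R$. For a prime $p$ and $r\ge0$, put
\[
G_r=\gen{H,t,a_1,\dots,a_r\ :\ t\alpha t\inv=\beta,\ \ a_1^p=\alpha_1,\ \dots,\ a_r^p=\alpha_r}.
\]

\begin{proposition}\label{prop-Gr}
Each $G_r$ is a torsion-free non-elementary hyperbolic group. It has a finitely generated positive cone $P_r$ which contains $Q$ and for which $H$ is cofinal. The rank $k_r$ of $P_r$ satisfies $k_r\ge r$ and $k_{r+1}\le k_r+1$.
\end{proposition}

\begin{proof}
The group $G_0$ is hyperbolic by Theorem \ref{thm-comb}(1), and Proposition \ref{prop-HNN} provides $P_0$. Assume that $G_r$ is hyperbolic and that $P_r$ has been constructed.

Consider the action of $G_r$ on the Bass--Serre tree of its presentation as a graph of groups, with vertex groups $H,\gen{a_1},\dots,\gen{a_r}$. The edges at the vertex $H$ are stabilized by $H$-conjugates of $\gen\alpha,\gen\beta,\gen{\alpha_1},\dots,\gen{\alpha_r}$. So $\alpha_{r+1}$ fixes none of these edges, and $H$ is its only fixed vertex. A root of $\alpha_{r+1}$ commutes with it, and hence fixes this vertex and lies in $H$. Thus $\alpha_{r+1}$ is primitive in $G_r$, and $G_{r+1}$ is hyperbolic by Theorem \ref{thm-comb}(2). All the $G_r$ contain $H$, so they are non-elementary.

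The element $\alpha_{r+1}$ lies in $Q\subset P_r$. Its powers are cofinal in $H$, and hence in $G_r$. Let $Y$ be a generating set of $P_r$ of size $k_r$, and let $b\in Y$ be the least element. Apply Corollary \ref{cor-amalgam} to $G_r$ and $\gen{a}$, where $a=a_{r+1}$. We obtain a positive cone $P_{r+1}\supset P_r$ of $G_{r+1}$ for which $G_r$, and therefore $H$, is cofinal. It is generated by $Y$, $a$ and $a^{1-p}b$. The generator $b=a^{p-1}\cdot a^{1-p}b$ is redundant, so $k_{r+1}\le k_r+1$.

Killing $H$ and $t$ shows that $G_r$ maps onto $(\Z/p\Z)^r$. Generators of $P_r$ also generate the group $G_r$, so $k_r\ge r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-fg}]
The group $G_0$ with the cone $P_0$ proves the first assertion. Neither $k_0$ nor $\beta_1=\dim H_1(G_0;\Q)$ depends on $p$. Let $k>k_0+\beta_1$, and let $p$ be any prime. The sequence $k_r$ is unbounded and increases by at most one at each step, so $k_r=k$ for some $r$. Moreover $r\ge k-k_0>\beta_1$.

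Adjoining roots does not change rational first homology, so $H_1(G_r;\Z)$ has free rank $\beta_1$. It maps onto $(\Z/p\Z)^r$ with $r>\beta_1$, so it has $p$-torsion. A finitely generated abelian group has $p$-torsion for only finitely many primes. As $p$ varies, we therefore obtain infinitely many isomorphism types of hyperbolic groups with a positive cone of rank $k$.
\end{proof}

\section{Regular positive cone languages are distorted}\label{sec-dist}

It remains to prove parts (1) and (2) of Theorem \ref{thm-dist}. Let $L$ be a regular language representing a positive cone $P$ of $G$, accepted by an automaton with $\kappa$ states. We use the word metric $d_G$ given by the alphabet of $L$. Our starting point is the observation, used in \cite{HS,AABR}, that the words of $L$ must avoid large balls of negative elements.

\begin{lemma}\label{lem-avoid}
Let $m$ be the largest element of the ball of radius $n$ about $1$. For every $f\in G\setminus\{1\}$, there is a path in the Cayley graph from $m$ to either $fm$ or $f\inv m$ which has length at most $\Delta_L(2n+|f|)$, and whose vertices $y$ all satisfy $|y|>n-\kappa$.
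\end{lemma}

\begin{proof}
One of the elements $m\inv f^{\pm1}m$ is positive, so it is represented by a word $w\in L$ of length at most $\Delta_L(2n+|f|)$. Read $w$ as a path starting at $m$. Any prefix of $w$ can be extended to a word of $L$ by fewer than $\kappa$ letters. So each vertex of the path is within $\kappa$ of $mg$ for some $g\in P$. Since $mg>m$, we have $|mg|>n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-dist}(2)]
Let the Cayley graph be $\delta$-hyperbolic, with $\delta>0$. Choose $f_1,f_2\in G$ with no common fixed point in $\partial G$. There is $K$ such that, for every $m\in G$, some $f\in\{f_1,f_2\}$ has the property that the geodesics from $m$ to $fm$ pass within $K$ of $1$. Indeed, otherwise there would be a sequence $m_j$ with Gromov products $(m_j\mid f_im_j)_1\to\infty$ for $i=1,2$, and any limit of $m_j$ in $\partial G$ would be fixed by both elements. Translating by $f\inv$, the geodesics from $m$ to $f\inv m$ pass within $K+|f|$ of $1$.

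Apply Lemma \ref{lem-avoid} with this $f$, and let $\ell$ be the length of the resulting path. By \cite[Proposition III.H.1.6]{BH}, each point of a geodesic with the same endpoints is within $\delta\log_2\ell+1$ of the path. Hence
\[
n-\kappa\le K+|f|+\delta\log_2\Delta_L(2n+|f|)+2 .
\]
Since $\Delta_L$ is non-decreasing, the exponential lower bound follows.
\end{proof}

For part (1), exponential divergence is replaced by superlinear divergence along a loxodromic axis. This phenomenon is due to Sisto \cite{Sis}, and we include the short argument that we need.

\begin{proof}[Proof of Theorem \ref{thm-dist}(1)]
Let $G$ act acylindrically and non-elementarily on a geodesic hyperbolic space with base point $x_0$. By \cite[Theorem 1.1]{Osin}, there are loxodromic elements $f_1,f_2$ with no common endpoint. For $f\in\{f_1,f_2\}$ and $y\in G$, let $\nu_f(y)$ be the least integer $j$ minimizing the distance from $yx_0$ to $f^jx_0$. Then $\nu_f(fy)=\nu_f(y)+1$. The standard properties of nearest point projection to quasi-geodesics give a constant $K$ such that:
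\begin{enumerate}
\item[(a)] every $y\in G$ has $|\nu_{f_1}(y)|\le K$ or $|\nu_{f_2}(y)|\le K$;
\item[(b)] if $|\nu_f(y)-\nu_f(y')|\ge K$, then every geodesic from $yx_0$ to $y'x_0$ passes within $K$ of $f^jx_0$ for each $j$ in the closed interval between $\nu_f(y)$ and $\nu_f(y')$.
\end{enumerate}
By acylindricity, there is an integer $\ell\ge K$ such that, for both choices of $f$, only finitely many elements move both $x_0$ and $f^\ell x_0$ by at most $2K+2$.

Fix an integer $D\ge1$. We claim that there is $R$ such that
\begin{equation}\label{eq-div}
d_G(y,y')\le D\ \text{ and }\ |\nu_f(y)-\nu_f(y')|\ge\ell\quad\Longrightarrow\quad d_G(y,f^{\nu_f(y)})\le R .
\end{equation}
For each $s\in G$ with $|s|\le D$, choose a geodesic from $x_0$ to $sx_0$. The union $Z$ of these geodesics is covered by finitely many balls of radius $1$. By the choice of $\ell$, only finitely many $g\in G$ send both $x_0$ and $f^\ell x_0$ within $K$ of $Z$. Under the hypothesis of \eqref{eq-div}, property (b) shows that $y\inv f^j$ is such an element for $j=\nu_f(y)$ or for $j=\nu_f(y)-\ell$. This proves the claim.

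Let $\mu=\max(|f_1|,|f_2|)$. Let $n$ be large, let $k=\lfloor n/(2\mu)\rfloor$, and let $m$ be as in Lemma \ref{lem-avoid}. By (a), we can choose $f$ with $|\nu_f(m)|\le K$. The lemma, applied to $f^k$, gives a path from $m$ to $f^{\pm k}m$ of length at most $\Delta_L(3n)$. Let $y_0=m,y_1,\dots$ be every $D$th vertex of this path, followed by its endpoint. Since $\nu_f(f^{\pm k}m)=\nu_f(m)\pm k$, there is a first $i$ with $|\nu_f(y_i)-\nu_f(m)|\ge k$.

For $j<i$ we have $|f^{\nu_f(y_j)}|\le n/2+\mu K$, while $|y_j|>n-\kappa$. When $n$ is large, these two elements are more than $R$ apart, so $|\nu_f(y_{j+1})-\nu_f(y_j)|<\ell$ by \eqref{eq-div}. Hence $i\ge k/\ell$, and $\Delta_L(3n)\ge D(k/\ell-1)$. It follows that
\[
\liminf_{n\to\infty}\frac{\Delta_L(3n)}{n}\ge\frac{D}{2\mu\ell}.
\]
The constants $\mu$ and $\ell$ do not depend on $D$, which was arbitrary. As $\Delta_L$ is non-decreasing, we conclude that $\Delta_L(n)/n\to\infty$.
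\end{proof}

\end{document}
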